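# The continuity threshold for uniqueness of spin systems with positive rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Continuous flip rates on $\mathbb Z^d$ always admit a spin system, but they need not determine it. For rates bounded away from zero and infinity, we find how much continuity is required. Let $v_n$ decrease to zero with $n^dv_n^2$ non-decreasing. The martingale problem is well posed for all rates whose $n$-th variation is at most $v_n$ if and only if $\sum_n n^{-d-1}v_n^{-2}=\infty$. The critical decay exponent is therefore $d/2$, whereas Liggett's criterion needs an exponent larger than $d$. When the series converges, uniqueness fails for a translation invariant, arbitrarily small perturbation of independent flips.

## 1. Introduction

Let $\mathcal X=\{-1,1\}^{\mathbb Z^d}$, $d\ge1$, and let $\eta^x$ be the configuration $\eta$ with its spin at $x$ reversed. A family of continuous functions $c_x:\mathcal X\to[0,\infty)$, the *flip rates*, defines an operator on local functions,
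$$\Omega f(\eta)=\sum_x c_x(\eta)\,[f(\eta^x)-f(\eta)].$$
A *spin system* with these rates is a solution of the martingale problem for $\Omega$. There can be several solutions with the same initial configuration, because influence can arrive from infinity in finite time. The *uniqueness problem* asks which rates exclude this. With $B_n=\{x:|x|\le n\}$ the ball for the supremum norm, we measure continuity by the *variations*
$$\operatorname{var}_n(c)=\sup_x\ \sup\{|c_x(\eta)-c_x(\zeta)|:\ \eta=\zeta\text{ on }x+B_n\}.$$
We determine which bounds on the variations force uniqueness for positive rates.

The standard sufficient condition for uniqueness is that of Liggett [Lig72],
$$\sup_x\sum_y\ \sup_\eta|c_x(\eta^y)-c_x(\eta)|<\infty. \tag{1}$$
Other proofs, weighted versions and related criteria are in [HS76, GG76, Gra78, Eza12]. To deduce (1) from $\operatorname{var}_n(c)\le v_n$ one needs $\sum_n n^{d-1}v_n<\infty$, which for power laws means an exponent larger than $d$. Continuity alone is known to be insufficient; see [HS76, GG76, GG77, Gra80] and [Lig85, Section I.7]. To our knowledge, the boundary between the two behaviours had not been located in any dimension. Theorem 1 proves uniqueness when $\sum_n n^{-d-1}v_n^{-2}$ diverges. Theorem 2 gives a translation invariant counterexample whenever this series converges. Corollary 1 identifies the critical exponent $d/2$ and the critical logarithmic correction, and Corollary 2 gives convergence of finite-volume dynamics. We apply the results to long-range majority rules and to Metropolis dynamics with many-body interactions.

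For uniqueness we compare two solutions through the relative entropy of their trajectories on finite sets of sites. Changes of measure were already used for spin systems in [HS76]. Squared variations are familiar from the theory of $g$-measures [JÖ03], and our Lemma 1 combines the chain rule, the $\chi^2$ bound and the Bretagnolle–Huber inequality as Gallesco and Takahashi do for chains of infinite order [GT20, Lemmas 1 and 6]. We obtain a hierarchy of differential inequalities of the kind introduced by Lacker [Lac21] for propagation of chaos. Lacker, Yeung and Zhou [LYZ24] interpreted such hierarchies through a growing random set, with adjustable rates. The additional step here is a growth process on families of cubes, whose rates depend on the current scales and which does not explode under the optimal condition.

In the counterexample one bit is passed from large scales to small ones, as in the construction of Bramson and Kalikow [BK93]. To reach the exact threshold, the errors made along the way must be corrected at a bounded relative cost in time. That this is possible along a line of noisy channels was shown by Rajagopalan and Schulman [RS94]. We adapt the hierarchical repetition scheme of Ling and Scarlett [LS22] to channels of unequal quality, and realize it with translation invariant flip rates.

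## 2. Definitions

A function on $\mathcal X$ is *local* if it depends on finitely many spins. Put $(\theta_z\eta)(y)=\eta(z+y)$. The rates are *translation invariant* if $c_x=c_0\circ\theta_x$ for all $x$.

Let $(\eta_t)_{t\ge0}$ be the canonical process on the Skorokhod space $D([0,\infty),\mathcal X)$. A probability measure $\mathbb P$ on this space is a *solution from* $\xi\in\mathcal X$ if $\eta_0=\xi$ almost surely and
$$f(\eta_t)-\int_0^t\Omega f(\eta_s)\,ds$$
is a martingale for every local $f$. The martingale problem is *well posed* if there is exactly one solution from each $\xi$.

We use the following standard facts about bounded continuous rates ([HS76], [Lig85, Sections I.5 and I.6]).

- **(F1)** A solution from each $\xi$ exists. Suppose the rates $c^n$ are uniformly bounded, $c^n_x\to c_x$ uniformly for each $x$, and $\mathbb P_n$ is a solution for $c^n$ from $\xi$. Then $(\mathbb P_n)$ is relatively compact, and its limit points are solutions for $c$ from $\xi$.
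- **(F2)** Under any solution, the flips at $x$ form a point process with intensity $c_x(\eta_{t-})$, and no two sites flip simultaneously. The martingale associated with $f$ has predictable quadratic variation $\int_0^t\Gamma f(\eta_s)\,ds$, where $\Gamma f(\eta)=\sum_xc_x(\eta)[f(\eta^x)-f(\eta)]^2$.
- **(F3)** If the problem is well posed, its solutions form a Feller process. A probability measure $\mu$ is then invariant if and only if $\int\Omega f\,d\mu=0$ for all local $f$.

A *modulus* is a positive non-increasing sequence $(v_n)_{n\ge1}$ such that $v_n\to0$ and $n^dv_n^2$ is non-decreasing. Variations of order $O(n^{-d/2})$ are dominated by a modulus of the form $Cn^{-d/2}$, so the last requirement does not exclude rapidly decaying variations.

## 3. Results

We consider rates with the following property.

**Assumption $(\mathcal A)$.** There is $\varepsilon\in(0,1)$ such that $\varepsilon\le c_x(\eta)\le1/\varepsilon$ for all $x$ and $\eta$.

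**Theorem 1.** *Let $v$ be a modulus with*
$$\sum_{n\ge1}\frac1{n^{d+1}v_n^2}=\infty. \tag{2}$$
*If $c$ satisfies Assumption $(\mathcal A)$ and $\operatorname{var}_n(c)\le v_n$ for all $n\ge1$, then the martingale problem is well posed.*

**Theorem 2.** *Let $v$ be a modulus for which the series in (2) converges, and let $\delta\in(0,1/2)$. There are translation invariant rates with $|c_x-1/2|\le\delta$ and $\operatorname{var}_n(c)\le v_n$ for all $n\ge1$, and a configuration $\xi$, such that the martingale problem has at least two solutions from $\xi$.*

**Corollary 1.** *Under Assumption $(\mathcal A)$, the following hold, with or without translation invariance.*

1. *For $s>0$, the bound $\operatorname{var}_n(c)=O(n^{-s})$ forces well-posedness if and only if $s\ge d/2$.*
2. *For $a\ge0$, the bound $\operatorname{var}_n(c)=O(n^{-d/2}(\log n)^a)$ forces well-posedness if and only if $a\le1/2$.*

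**Corollary 2.** *Under the hypotheses of Theorem 1, the rates determine a Feller process. It is the weak limit of the dynamics in $B_n$ with arbitrary frozen boundary conditions. Its invariant measures are the $\mu$ with $\int\Omega f\,d\mu=0$ for all local $f$.*

**Remark 1.** Theorem 1 is optimal among conditions given by a modulus, but it does not contain Liggett's theorem. Condition (1) allows vanishing rates, and it holds for summable pair interactions however slowly they decay. Section 8.1 gives rates covered by Theorem 1 and not by (1).

**Remark 2.** For the rates of Theorem 2, the closure of $\Omega$ is not a Markov generator, since that would imply well-posedness [Lig85, Theorem I.5.2]. We do not claim that these rates are attractive or reversible.

## 4. Technical lemmas

Lemmas 1 and 2 are used for Theorem 1, and Lemmas 3–5 for Theorem 2.

Assume $(\mathcal A)$, and let $\mathbb P,\mathbb Q$ be solutions from the same configuration. For finite $\Lambda\subset\mathbb Z^d$, let $\mathcal F_t^\Lambda$ be generated by the $\eta_s(x)$ with $s\le t$ and $x\in\Lambda$. Define
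$$H_t(\Lambda)=D_{\rm KL}\big(\mathbb P|_{\mathcal F_t^\Lambda}\,\big\|\,\mathbb Q|_{\mathcal F_t^\Lambda}\big),\qquad G_t(\Lambda)=1-e^{-H_t(\Lambda)},$$
$$\Delta_t^\Lambda f=\mathbb E_{\mathbb P}[f(\eta_t)\mid\mathcal F_t^\Lambda]-\mathbb E_{\mathbb Q}[f(\eta_t)\mid\mathcal F_t^\Lambda].$$

**Lemma 1.** *The measures $\mathbb P$ and $\mathbb Q$ are equivalent on $\mathcal F_t^\Lambda$. The function $t\mapsto H_t(\Lambda)$ is Lipschitz and vanishes at $0$, and for almost every $t$,*
$$\frac d{dt}H_t(\Lambda)\le\frac1\varepsilon\sum_{x\in\Lambda}\mathbb E_{\mathbb P}\big[(\Delta_t^\Lambda c_x)^2\big]. \tag{3}$$
*If $f$ depends only on the spins in a finite set $\Lambda'\supset\Lambda$, then*
$$\mathbb E_{\mathbb P}\big[(\Delta_t^\Lambda f)^2\big]\le4\|f\|_\infty^2\,e^{H_t(\Lambda)}\big(G_t(\Lambda')-G_t(\Lambda)\big). \tag{4}$$

*Proof.* We use two facts about multivariate point processes with bounded intensities ([Bré81, Chapters II and VI], [Jac75]). First, the intensity in the filtration of the process itself is a predictable version of the conditional expectation of its intensity in any larger filtration. Second, if the former intensities are $\lambda_x$, the law up to time $t$ has density
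$$\prod_x\exp\Big(\int_0^t\log\lambda_x\,dN_x-\int_0^t(\lambda_x-1)\,ds\Big)$$
with respect to independent unit Poisson processes $N_x$.

Apply these facts to the flips in $\Lambda$. In their own filtration, their intensities under $\mathbb P$ and $\mathbb Q$ are versions of
$$p_x(s)=\mathbb E_{\mathbb P}[c_x(\eta_s)\mid\mathcal F_s^\Lambda],\qquad q_x(s)=\mathbb E_{\mathbb Q}[c_x(\eta_s)\mid\mathcal F_s^\Lambda].$$
Both lie in $[\varepsilon,1/\varepsilon]$. Hence the two laws are equivalent, and
$$H_t(\Lambda)=\sum_{x\in\Lambda}\int_0^t\mathbb E_{\mathbb P}\Big[p_x\log\frac{p_x}{q_x}-p_x+q_x\Big]ds .$$
Since $0\le p\log(p/q)-p+q\le(p-q)^2/q$, we obtain the Lipschitz property and (3).

Let $\mathcal D$ be the relative entropy between the conditional laws, given $\mathcal F_t^\Lambda$, of the trajectory on $\Lambda'\times[0,t]$ under $\mathbb P$ and $\mathbb Q$. The chain rule gives $\mathbb E_{\mathbb P}\mathcal D=H_t(\Lambda')-H_t(\Lambda)$. The Bretagnolle–Huber inequality $d_{\rm TV}^2\le1-e^{-D_{\rm KL}}$ [BH79] gives
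$$(\Delta_t^\Lambda f)^2\le4\|f\|_\infty^2(1-e^{-\mathcal D}).$$
Jensen's inequality now yields (4). ∎

For a modulus $v$, put
$$u_j=v_{2^j},\qquad w_j=2^{jd}u_j^2\quad(j\ge0),\qquad a_0=1/\varepsilon,\qquad a_j=u_{j-1}-u_j\quad(j\ge1).$$
The next lemma is a variant of the decomposition in [Kal90].

**Lemma 2.** *If $(\mathcal A)$ holds and $\operatorname{var}_n(c)\le v_n$ for all $n$, then $c_x=\sum_{j\ge0}c_{x,j}$, where $c_{x,j}$ depends only on the spins in $x+B_{2^j}$ and $\|c_{x,j}\|_\infty\le a_j$.*

*Proof.* Let $m_j(\eta)$ and $M_j(\eta)$ be the infimum and supremum of $c_x$ over configurations equal to $\eta$ on $x+B_{2^j}$. Set $f_0=m_0$ and $f_j=\max(f_{j-1},M_j-u_j)$. By induction,
$$f_j\le c_x\le M_j\le f_j+u_j.$$
Since $M_j\le M_{j-1}\le f_{j-1}+u_{j-1}$, we have $0\le f_j-f_{j-1}\le a_j$. Take $c_{x,0}=f_0$ and $c_{x,j}=f_j-f_{j-1}$. ∎

In the rest of this section, $R\ge2$ is an integer and $R^{\mathbb Z}=\{R^i:i\in\mathbb Z\}$.

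**Lemma 3.** *Let $(\rho_k)_{k\ge1}$ be positive and summable. There are $P_k\in R^{\mathbb Z}$ such that:*

1. *$P_k\ge\rho_k$ for all $k$, and $\sum_kP_k<\infty$;*
2. *$P_{k+1}\ge P_k/R$ for all $k$;*
3. *for every $P$, an interval of indices on which $P_k\le P$ contains at most $R^2$ indices with $P_k=P$.*

*Proof.* Let $S_k=R^2\sum_{j\le k}\rho_j^2$, and choose $P_*\in R^{\mathbb Z}$ with $P_*^2>S_\infty$. Let $U$ be uniform on $[0,P_*^2)$ and put $J_k=[U+S_{k-1},U+S_k)$. Let $p_k$ be the largest $P\in R^{\mathbb Z}$, $P\le P_*$, such that $J_k$ meets $P^2\mathbb Z$.

The interval $J_k$ has length $R^2\rho_k^2$. Therefore $p_k\ge\rho_k$, and
$$\mathbb E\,p_k\le\sum_{P\in R^{\mathbb Z}}P\min(1,R^2\rho_k^2/P^2)\le4R\rho_k.$$
Fix a value of $U$ for which $\sum p_k<\infty$.

Suppose that $p_k\le P<P_*$ on an interval of indices, with $P\in R^{\mathbb Z}$. The union of the corresponding $J_k$ is an interval that avoids $R^2P^2\mathbb Z$, so it contains at most $R^2-1$ multiples of $P^2$. Thus at most $R^2-1$ of these indices have $p_k=P$. The same bound holds for $P=P_*$, a value taken at most once.

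Set $P_1=p_1$ and $P_k=\max(p_k,P_{k-1}/R)$. Properties 1 and 2 follow. In an interval on which $P_k\le P$, an index with $P_k=P$ either has $p_k=P$ or is the first index of the interval. This proves property 3. ∎

**Lemma 4.** *Let $N^1,\dots,N^m$ be bounded càdlàg martingales of finite variation on $[0,T]$, started at zero, no two of which jump simultaneously. Suppose that $d\langle N^i\rangle_t\le\lambda_i(t)\,dt$, with $\lambda_i$ deterministic and $\int_0^T\lambda_i\le\vartheta$. Then, for $\gamma>0$,*
$$\mathbb P\Big[\sup_{t\le T}|N^i_t|>\gamma\text{ for all }i\Big]\le(e\vartheta/\gamma^2)^m.$$

*Proof.* Stop each martingale when its absolute value first exceeds $\gamma$, and put $\Pi_t=\prod_i(1+(N^i_t)^2/\vartheta)$. The factors have finite variation and no common jumps, so the product rule has no cross terms. Each factor is at least $1$, hence
$$\mathbb E\,\Pi_t\le1+\int_0^t\vartheta^{-1}\sum_i\lambda_i(s)\,\mathbb E\,\Pi_s\,ds.$$
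Gronwall's lemma gives $\mathbb E\,\Pi_T\le e^m$. On the event in question, $\Pi_T\ge(\gamma^2/\vartheta)^m$. ∎

The last lemma adapts the recursion in [LS22, Lemma 1]. Since our faults will not be independent, we count sets of faults, as is done for local stochastic noise in fault-tolerant computation [AGP06].

Let $(P_k)$ be as in Lemma 3, and let $k_0\le n$ satisfy $P_{k_0}=\max_{k\ge k_0}P_k$. A *slot* is a pair $(k,I)$ with $k_0\le k\le n$ and $I=[mP_k,(m+1)P_k)\subset[0,P_{k_0})$ for an integer $m$.

**Lemma 5.** *Suppose that a random set of slots is declared faulty, and that any $m$ distinct slots are all faulty with probability at most $\pi^m$, where $\pi=R^{-6}/2$. Then the following holds on an event of probability at least $1-R^{-4}$. If Borel sets $W_{k_0},\dots,W_{n+1}\subset[0,P_{k_0})$ satisfy $W_{n+1}=\emptyset$ and*
$$(k,I)\text{ not faulty and }\operatorname{Leb}(W_{k+1}\cap I)\le P_k/R\quad\Longrightarrow\quad W_k\cap I=\emptyset \tag{5}$$
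*for every slot, then $W_{k_0}=\emptyset$.*

*Proof.* Call an integer interval $J=[k,l]\subset[k_0,n]$ a *segment* if $P_k=\max_{j\in J}P_j$. For each segment $J$ and slot $(k,I)$, we construct a deterministic family $\mathcal B(J,I)$ of sets of slots $(j,I')$, with $j\in J$ and $I'\subset I$, such that:

- $\sum_{S\in\mathcal B(J,I)}\pi^{|S|}\le R^{-4}$;
- if (5) holds, $W_{l+1}\cap I=\emptyset$, and no member of $\mathcal B(J,I)$ is entirely faulty, then $W_k\cap I=\emptyset$.

We use induction on $|J|$. Let $k=k_1<\dots<k_r$ be the indices $j\in J$ with $P_j=P_k$, so that $r\le R^2$. Put $k_{r+1}=l+1$ and $J_i=[k_i+1,k_{i+1}-1]$. By Lemma 3(2), each non-empty $J_i$ is a shorter segment, with maximal value $P_k/R$.

Divide $I$ into $R$ equal intervals $I_1,\dots,I_R$. Let $\mathcal B(J,I)$ consist of the singletons $\{(k_i,I)\}$ and of all unions
$$S\cup S',\qquad S\in\mathcal B(J_i,I_a),\quad S'\in\mathcal B(J_i,I_{a'}),\quad a<a',\quad J_i\ne\emptyset.$$
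In each union, $S$ and $S'$ are disjoint. The total weight is thus at most $R^2\pi+R^2\cdot\frac{R^2}2\cdot R^{-8}=R^{-4}$.

Suppose no member of $\mathcal B(J,I)$ is entirely faulty and $W_{k_{i+1}}\cap I=\emptyset$. Then $W_{k_i+1}$ meets at most one $I_a$. This follows from the induction hypothesis if $J_i\neq\emptyset$, and is immediate otherwise. By (5), $W_{k_i}\cap I=\emptyset$. Descending from $i=r$ to $i=1$ completes the induction.

Finally, take $J=[k_0,n]$ and $I=[0,P_{k_0})$, and apply a union bound over $\mathcal B(J,I)$. ∎

## 5. Proof of Theorem 1

Existence is (F1). Let $\mathbb P,\mathbb Q$ be two solutions from the same configuration. We show that $G_t(\Lambda)=0$ for all $t$ and $\Lambda$. Constants in this section depend only on $d$, $\varepsilon$ and $v_1$.

The sequence $(w_j)$ is non-decreasing, and (2) is equivalent to $\sum_j1/w_j=\infty$ by Cauchy condensation. Moreover,
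$$u_{j-1}\le2^{d/2}u_j,\qquad a_j^2\le C2^{-jd}w_j,\qquad\sum_{j>K}a_j=u_K. \tag{6}$$

Let $\mathcal Q$ be a non-empty finite list of cubes $Q_i=z_i+B_{2^{k_i}}$, with integers $k_i\ge0$ and repetitions allowed. Write $\Lambda$ for their union and $G_t(\mathcal Q)=G_t(\Lambda)$. Set
$$\alpha=d-\tfrac12,\qquad V=V(\mathcal Q)=\sum_i2^{\alpha k_i}.$$
Let $K=K(\mathcal Q)\ge0$ be the integer with $2^{\alpha(K-1)}<V\le2^{\alpha K}$. All the $k_i$ are at most $K$, so
$$|\Lambda|\le3^d\sum_i2^{dk_i}\le3^d2^{K/2}V\le3^d2^{dK}. \tag{7}$$

Assign each $x\in\Lambda$ to one cube $Q_i$ containing it, and write $k(x)=k_i$. Let $\mathcal Q^{x,j}$ be the list $\mathcal Q$ with $x+B_{2^j}$ appended. Define
$$r_{\mathcal Q}(x,j)=\begin{cases}2^{|j-k(x)|/4}\,2^{-jd}\,w_K\,\mathbf 1\{x+B_{2^j}\not\subset\Lambda\},&0\le j\le K,\\ u_Ka_j,&j>K,\end{cases}$$
$$\mathcal LF(\mathcal Q)=\sum_{x\in\Lambda}\sum_{j\ge0}r_{\mathcal Q}(x,j)\,[F(\mathcal Q^{x,j})-F(\mathcal Q)].$$
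The total rate $r(\mathcal Q)=\sum_{x,j}r_{\mathcal Q}(x,j)$ is finite.

**Lemma 6.** *There is $C_1$ such that $\frac d{dt}G_t(\mathcal Q)\le C_1\mathcal LG_t(\mathcal Q)$ for every $\mathcal Q$ and almost every $t$.*

*Proof.* Put $D_{x,j}=G_t(\mathcal Q^{x,j})-G_t(\mathcal Q)\ge0$. It vanishes if $x+B_{2^j}\subset\Lambda$. Lemma 2, (4) and Minkowski's inequality give
$$\|\Delta_t^\Lambda c_x\|_{L^2(\mathbb P)}\le2e^{H_t(\Lambda)/2}\sum_ja_j\sqrt{D_{x,j}}.$$
Since $G'=e^{-H}H'$, inequality (3) yields
$$\frac d{dt}G_t(\mathcal Q)\le\frac4\varepsilon\sum_{x\in\Lambda}\Big(\sum_ja_j\sqrt{D_{x,j}}\Big)^2.$$
Split the inner sum at $K$. By Cauchy–Schwarz and (6),
$$\Big(\sum_{j\le K}a_j\sqrt{D_{x,j}}\Big)^2\le\Big(\sum_j2^{-|j-k(x)|/4}\Big)\sum_{j\le K}2^{|j-k(x)|/4}a_j^2D_{x,j}\le C\sum_{j\le K}r_{\mathcal Q}(x,j)D_{x,j},$$
$$\Big(\sum_{j>K}a_j\sqrt{D_{x,j}}\Big)^2\le u_K\sum_{j>K}a_jD_{x,j}.$$
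These two bounds prove the lemma. ∎

Let $w(y)=w_k$ for $2^{\alpha(k-1)}<y\le2^{\alpha k}$, and define
$$\Phi(s)=\int_1^s\frac{dy}{y\,w(y)},\qquad\Psi(\mathcal Q)=\Phi(V(\mathcal Q)).$$
By (2), $\Phi(s)\to\infty$ as $s\to\infty$.

**Lemma 7.** *There is $C_2$ such that $\mathcal L\Psi(\mathcal Q)\le C_2$ for every $\mathcal Q$.*

*Proof.* Consider first the terms with $j\le K$. The increment of $\Psi$ is at most $2^{\alpha j}/(Vw_K)$. A cube $Q_i$ with $k_i=k$ contains at most $C2^{(d-1)k+\min(j,k)}$ sites $x$ with $x+B_{2^j}\not\subset Q_i$. The sites assigned to $Q_i$ therefore contribute at most
$$\frac CV\sum_{j\le K}2^{(d-1)k+\min(j,k)}\,2^{|j-k|/4}\,2^{-j/2}=\frac{C2^{\alpha k}}V\sum_{j\le K}2^{-|j-k|/4}\le\frac{C'2^{\alpha k}}V.$$
The sum over all cubes is at most $C'$.

For $j>K$ we have $V+2^{\alpha j}\le2^{\alpha(j+2)}$, because $\alpha\ge1/2$. As $(w_i)$ is non-decreasing, the increment of $\Psi$ is at most $C\sum_{i=K}^j1/w_i$. Exchanging sums and using (6),
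$$\sum_{j>K}a_j\sum_{i=K}^j\frac1{w_i}\le C\sum_{i\ge K}\frac{u_i}{w_i}=C\sum_{i\ge K}\frac{2^{-id/2}}{\sqrt{w_i}}\le\frac{C'2^{-Kd/2}}{\sqrt{w_K}}=\frac{C'}{2^{Kd}u_K}.$$
Multiplying by $|\Lambda|u_K$ and using (7) gives a constant. ∎

Fix $\delta>0$ and put
$$U_t(\mathcal Q)=G_t(\mathcal Q)-\delta\big(\Psi(\mathcal Q)+C_1C_2t\big).$$
Then $U_0\le0$, and Lemmas 6 and 7 give $\frac d{dt}U_t\le C_1\mathcal LU_t$ for almost every $t$. Since $G\le1$ and $\Phi\to\infty$, we have $U_t(\mathcal Q)\le0$ for all $t$ whenever $V(\mathcal Q)$ is large enough.

Suppose this holds for all lists with $V\ge s+1$, and let $V(\mathcal Q)\ge s$. Every $\mathcal Q^{x,j}$ has $V\ge s+1$, so
$$\frac d{dt}U_t(\mathcal Q)\le-C_1r(\mathcal Q)\,U_t(\mathcal Q).$$
Hence $U_t(\mathcal Q)\le0$ for all $t$. After finitely many such steps, the inequality holds for every list.

Letting $\delta\to0$ gives $G\equiv0$. Thus $\mathbb P$ and $\mathbb Q$ agree on every $\mathcal F_t^\Lambda$, and $\mathbb P=\mathbb Q$. ∎

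## 6. Proof of Theorem 2

The rates will have the form
$$c_x(\eta)=\tfrac12\big(1-\eta(x)h_x(\eta)\big),\qquad|h_x|\le2\delta. \tag{8}$$
Write $\langle\varphi,\eta\rangle=\sum_x\varphi(x)\eta(x)$. For finitely supported $\varphi$,
$$\Omega\langle\varphi,\cdot\rangle(\eta)=-\langle\varphi,\eta\rangle+\langle\varphi,h(\eta)\rangle,\qquad\Gamma\langle\varphi,\cdot\rangle\le4\|\varphi\|_2^2. \tag{9}$$
The field $h$ will be a sum over spatial scales, called *levels*. Each level controls two linear statistics, its *registers*. It copies the output of the next larger level into one register while the other holds its own output, and the two registers exchange roles periodically.

Throughout, $R=400$ and $\gamma=1/R$. Constants denoted by $C$ depend only on $d$ and on three smooth functions fixed below. We choose, in this order, a scale ratio $\kappa$, a constant $D$, the configuration $\xi$ and a lowest level $k_0$.

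### 6.1. Scales and registers

Let $\kappa\ge16$ be an integer and put $L_k=\kappa^k$. The numbers $s_k=4L_k^{-d}v_{L_{k+2}}^{-2}$ are non-increasing. They are summable, by condensation of the series in (2). Define
$$\sigma_1=\max(s_1,1),\qquad\sigma_k=\max(s_k,\,k^{-2},\,\sigma_{k-1}/4),\qquad A_k=(L_k^d\sigma_k)^{-1/2}.$$
Then $(\sigma_k)$ is non-increasing and summable, and
$$A_k\le\tfrac12v_{L_{k+2}},\qquad A_k\le kL_k^{-d/2},\qquad\kappa^{-d/2}\le\frac{A_{k+1}}{A_k}\le2\kappa^{-d/2}\le\frac12. \tag{10}$$

Fix non-zero smooth functions $g_0,g_1$ on $\mathbb R^d$ with disjoint compact supports in $\{1/2<|y|<1\}$ and with $|\partial_1^dg_i|\le1$. Fix also a non-zero smooth $g$ with $0\le g\le1$, supported in $\{|y|<1\}$. Let $\nabla$ be the forward difference in the first coordinate of $\mathbb Z^d$, and put
$$\psi_{k,i}=L_k^d\,\nabla^d[g_i(\cdot/L_k)]\quad(i=0,1),\qquad\phi_k=g(\cdot/L_k).$$
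The value $\psi_{k,i}(x)$ is an average of $\partial_1^dg_i$ over points within $d/L_k$ of $x/L_k$. Consequently, for $\kappa$ large and all $k\ge1$:

- the $\psi_{k,i}$ have sum zero, and their supports are pairwise disjoint as $(k,i)$ varies;
- $\|\psi_{k,i}\|_2^2\ge L_k^d/C$ and $\sum_x\phi_k(x)\ge L_k^d/C$;
- each $\varphi\in\{\psi_{k,0},\psi_{k,1},\phi_k\}$ is supported in $B_{L_k}$, with $|\varphi|\le1$ and $|\nabla^d\varphi|\le CL_k^{-d}$.

A *field of level $k$* is a function on $\mathbb Z^d$ of the form
$$A_k\sum_{z\in\mathcal Z}\nu_z\,\psi_{k,i_z}(\cdot-z),$$
where $|\nu_z|\le1$, $i_z\in\{0,1\}$, and distinct points of $\mathcal Z$ are more than $2L_k$ apart. Such a field is bounded by $A_k$. Different levels are almost orthogonal, by the usual argument for wavelets with vanishing moments.

**Lemma 8.** *For each $j$, let $h^j$ be a field of level $j$, possibly zero. For $\varphi\in\{\psi_{k,0},\psi_{k,1},\phi_k\}$,*
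$$|\langle\varphi,h^k\rangle|\le CA_kL_k^d,\qquad\sum_{j\ne k}|\langle\varphi,h^j\rangle|\le C\kappa^{-d/2}A_kL_k^d.$$

*Proof.* For $j\ge k$, use $|\langle\varphi,h^j\rangle|\le CA_jL_k^d$ and (10).

For $j<k$, summing by parts $d$ times gives $|\langle\varphi,\psi_{j,i}(\cdot-z)\rangle|\le CL_j^{2d}L_k^{-d}$. At most $C(L_k/L_j)^d$ points $z$ contribute. By (10),
$$|\langle\varphi,h^j\rangle|\le CA_jL_j^d\le C\kappa^{-(k-j)d/2}A_kL_k^d.$$
Summing over $j$ proves the lemma. ∎

The registers are
$$Y_{k,i}(\eta)=\frac{\langle\psi_{k,i},\eta\rangle}{A_k\|\psi_{k,i}\|_2^2}.$$
Fix $\kappa$ so large that the second bound in Lemma 8 is at most $\gamma A_k\|\psi_{k,i}\|_2^2$. Suppose $h(\eta)=\sum_jh^j(\eta)$, where each $h^j(\eta)$ is a field of level $j$. Then (9) gives
$$\Big|\Omega Y_{k,i}+Y_{k,i}-\frac{\langle\psi_{k,i},h^k\rangle}{A_k\|\psi_{k,i}\|_2^2}\Big|\le\gamma,\qquad\Gamma Y_{k,i}\le C_3\sigma_k, \tag{11}$$
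with $C_3$ a constant of the same kind as $C$. Choose $D\ge1$ such that
$$C_3/D\le\gamma,\qquad\frac{2eC_3}{D\gamma^2}\le\frac{R^{-6}}2. \tag{12}$$
Let $(P_k)$ be given by Lemma 3 for $\rho_k=D\sigma_k$, and put $t_k=\sum_{j>k}P_j$.

### 6.2. The initial configuration and the rates

Choose $\xi\in\mathcal X$ such that $Y_{k,i}(\xi)\to0$ as $k\to\infty$ and, for all large $k$,
$$\langle\phi_k,\xi\rangle\ge\tfrac14\sum_x\phi_k(x),\qquad\#\{y\in B_{L_k}:\xi(y+z)\ne\xi(y)\}\ge\tfrac13|B_{L_k}|\quad\text{for }0<|z|\le2L_k. \tag{13}$$
Independent spins of mean $1/2$ have these properties almost surely. Indeed, $\mathbb E\,Y_{k,i}^2\le C\sigma_k$ is summable. The first inequality in (13) fails with probability $O(L_k^{-d})$, by Chebyshev's inequality. Each count in the second has mean $\frac38|B_{L_k}|$, so by the bounded differences inequality it is too small with probability at most $e^{-L_k^d/C}$. The Borel–Cantelli lemma applies.

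The configuration $\xi$ allows a translation invariant rule to recover both the origin and the elapsed time. Say that $z$ is a *$k$-match* of $\eta$ if $\eta(z+y)=\xi(y)$ for at least nine tenths of the $y\in B_{L_k}$. A *$k$-centre* is a $k$-match with no other $k$-match within distance $2L_k$. For large $k$, define the *clock*
$$\tau_k(\eta)=-\log\max\big(m_k(\eta),\tfrac13\big),\qquad m_k(\eta)=\frac{\langle\phi_k,\eta\rangle}{\langle\phi_k,\xi\rangle}.$$

For real $y$, let $[y]\in[-1/2,1/2)$ be its representative modulo $1$. Put $\beta(y)=1$ if $[y]\ge0$, and $\beta(y)=-1$ otherwise. For $b=\pm1$,
$$|[y-b/4]|<1/4\quad\Longrightarrow\quad\beta(y)=b. \tag{14}$$
The index of the register being written by level $k$ at time $t\in\mathbb R$, and the output of that level, are
$$i_k(t)=\Big\lfloor\frac{t-t_k}{P_k}\Big\rfloor\bmod2,\qquad O_k(t,\eta)=\beta\Big(\frac{Y_{k,1-i_k(t)}(\eta)}{P_k}\Big).$$

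Given $\eta$, let $i=i_k(\tau_k(\eta))$, and let $b'=O_{k+1}(\tau_k(\eta),\eta)$ be the *input* of level $k$. Define
$$F_k(\eta,x)=-2\Big[\frac{Y_{k,i}(\eta)}{P_k}-\frac{b'}4\Big]\psi_{k,i}(x), \tag{15}$$
$$h^k_x(\eta)=A_k\sum_{z\text{ a }k\text{-centre of }\eta}F_k(\theta_z\eta,x-z),\qquad h=\sum_{k\ge k_0}h^k.$$
Here $k_0$ is a large index with $P_{k_0}=\max_{k\ge k_0}P_k$. There are arbitrarily large such indices because $P_k\to0$. Let $c$ be given by (8).

These rates are translation invariant, and $h^k(\eta)$ is a field of level $k$ for every $\eta$. In particular, $|h|\le2A_{k_0}\le2\delta$ for $k_0$ large. The function $h^k_x$ depends only on spins within distance $L_k+L_{k+1}\le L_{k+2}$ of $x$. If $k$ is the first index with $k\ge k_0$ and $L_{k+2}>n$, then (10) gives
$$\operatorname{var}_n(c)\le\sum_{j\ge k}A_j\le2A_k\le v_{L_{k+2}}\le v_n.$$

It remains to find two solutions. For $n\ge k_0$ and $b=\pm1$, define $c^{n,b}$ by deleting all levels above $n$ and replacing the input of level $n$ by the constant $b$. Then $c^{n,b}\to c$ uniformly, for either value of $b$. Let $\mathbb P^{n,b}$ be a solution for $c^{n,b}$ from $\xi$. Put $t_*=t_{k_0-1}$ and $T=t_*+P_{k_0}$, and note that $T\to0$ as $k_0\to\infty$. We shall prove that, for $k_0$ large,
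$$\mathbb P^{n,b}\big[O_{k_0}(t_*,\eta_{t_*})=b\big]\ge\tfrac34\qquad\text{for all }n\ge k_0,\ b=\pm1. \tag{16}$$
From now on, $\Omega$, $\Gamma$ and $h$ refer to $c^{n,b}$. All estimates are uniform in $n$ and $b$.

### 6.3. Recovering the origin and the time

**Lemma 9.** *If $k_0$ is large, there is an event $\mathcal G$ with $\mathbb P^{n,b}[\mathcal G]\ge7/8$ on which, for all $k_0\le k\le n$ and $t\le T$:*

1. *the origin is a $k$-centre of $\eta_t$;*
2. *$|Y_{k,i}(\eta_t)|\le\gamma$ for $i=0,1$;*
3. *$|\tau_k(\eta_t)-t|\le CA_k$.*

*Proof.* We may assume $T\le3^{-d}/20$. All rates are at most $1$, so the number of flips in $B_{3L_k}$ up to time $T$ has compensator at most $|B_{L_k}|/20$. By Chebyshev's inequality for the compensated count, there are at most $|B_{L_k}|/10$ such flips, except with probability $CL_k^{-d}$. In that case the origin remains a $k$-match. By (13), every $z$ with $0<|z|\le2L_k$ has a mismatch fraction of at least $1/3-1/10>1/10$. This gives assertion 1.

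By (11) and Lemma 8, $|\Omega Y_{k,i}+Y_{k,i}|\le C$. By Doob's inequality, the martingale part of $Y_{k,i}(\eta_t)$ stays in $[-\gamma/10,\gamma/10]$ except with probability $C\sigma_k$. Gronwall's lemma then gives
$$\sup_{t\le T}|Y_{k,i}(\eta_t)|\le e\big(|Y_{k,i}(\xi)|+CT+\gamma/10\big),$$
which is at most $\gamma$ for $k_0$ large.

Finally, $m_k(\xi)=1$. By (9), (13) and Lemma 8,
$$|\Omega m_k+m_k|\le CA_k,\qquad\Gamma m_k\le CL_k^{-d}.$$
The martingale part of $m_k(\eta_t)$ stays in $[-A_k,A_k]$ except with probability $CL_k^{-d}A_k^{-2}=C\sigma_k$. In that case $|m_k(\eta_t)-e^{-t}|\le CA_k$ on $[0,T]$. Since $e^{-t}>1/3$ there, assertion 3 follows.

The total probability of failure is at most $C\sum_{k\ge k_0}(L_k^{-d}+\sigma_k)$, which is at most $1/8$ for $k_0$ large. ∎

Call $t$ a *clock error* of level $k$ if $i_k(\tau_k(\eta_t))\ne i_k(t)$ or $i_{k+1}(\tau_k(\eta_t))\ne i_{k+1}(t)$. On $\mathcal G$, a clock error in $[0,T]$ lies within $CA_k$ of a discontinuity of $i_k$ or $i_{k+1}$. The discontinuities of each of these functions are at least $P_k/R$ apart, by Lemma 3(2). Also $A_k/P_k\le k^3L_k^{-d/2}\to0$. Taking $k_0$ larger if necessary, we obtain on $\mathcal G$ that
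$$\text{clock errors of level }k\text{ occupy measure at most }\gamma P_k\text{ in any subinterval of }[0,T]\text{ of length }2P_k. \tag{17}$$
This is the last requirement on $k_0$.

### 6.4. Transmission of the bit

Let $W_{n+1}=\emptyset$. For $k_0\le k\le n$, record the wrong outputs of level $k$ in the set
$$W_k=\{s\in[0,P_{k_0}):\ O_k(t_{k-1}+s,\eta_{t_{k-1}+s})\ne b\}.$$
If $t_k+s$ is not a clock error of level $k$ and $s\in[0,P_{k_0})\setminus W_{k+1}$, the input of level $k$ at time $t_k+s$ is $b$.

Consider a slot $(k,I)$, and write $P=P_k$, $I=[mP,(m+1)P)$, $i=m\bmod2$ and $t'=t_k+mP$. Register $(k,i)$ has the *writing phase* $[t',t'+P)=t_k+I$, followed by the *holding phase* $[t'+P,t'+2P)=t_{k-1}+I$. Both lie in $[0,T]$. Put
$$Z(\eta)=\Big[\frac{Y_{k,i}(\eta)}P-\frac b4\Big],\qquad f=Z^2,\qquad N_t=f(\eta_t)-f(\eta_{t'})-\int_{t'}^t\Omega f(\eta_s)\,ds$$
for $t'\le t\le t'+2P$. Extend the martingale $N$ by constants before and after this interval. Declare the slot *faulty* if $\sup_t|N_t|>\gamma$.

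**Lemma 10.** *Any $r$ distinct slots are all faulty with probability at most $(R^{-6}/2)^r$. On $\mathcal G$, implication (5) holds for every slot.*

*Proof.* The function $y\mapsto[y]^2$ is $1$-Lipschitz. By (11), $d\langle N\rangle_t\le C_3\sigma_kP^{-2}dt$ on an interval of length $2P$, and the integral of this bound is at most $2C_3/D$.

Martingales of distinct slots have no common jumps. Indeed, different registers have disjoint supports, and different slots of one register use non-overlapping time intervals. Lemma 4 and (12) give the first assertion.

For the second, work on $\mathcal G$. Suppose that $(k,I)$ is not faulty and that $\operatorname{Leb}(W_{k+1}\cap I)\le P/R=\gamma P$. Let $E\subset[t',t'+2P)$ consist of the clock errors of level $k$ and of the times in $t_k+(W_{k+1}\cap I)$. By (17), $\operatorname{Leb}(E)\le2\gamma P$.

The origin is a $k$-centre, so it is the only centre contributing to $h^k$ on $B_{L_k}$. Hence the quantity
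$$\nu_t=\frac{\langle\psi_{k,i},h^k(\eta_t)\rangle}{A_k\|\psi_{k,i}\|_2^2}$$
satisfies $|\nu_t|\le1$. By (15), outside $E$ it equals $-2Z(\eta_t)$ in the writing phase and $0$ in the holding phase. By (11) and Lemma 9(2),
$$|\Omega Y_{k,i}(\eta_t)-\nu_t|\le2\gamma.$$

For all real $y$ and $y'$ we have $[y+y']^2\le([y]+y')^2$. Applying this to each possible flip gives
$$\Omega f\le\frac{2Z}P\,\Omega Y_{k,i}+\frac{\Gamma Y_{k,i}}{P^2}.$$
We have $|2Z|\le1$ and $4f\le1$, and $\Gamma Y_{k,i}/P\le\gamma$ by (12). Therefore, on $[t',t'+2P)$,
$$P\,\Omega f(\eta_t)\le-4f(\eta_t)\,\mathbf 1\{t<t'+P\}+3\gamma+2\,\mathbf 1_E(t).$$

The function $y(t)=f(\eta_t)-N_t$ is absolutely continuous, with $y(t')\le1/4$. Since $|N_t|\le\gamma$, almost everywhere
$$Py'\le-4y+7\gamma+2\,\mathbf 1_E\quad\text{in the writing phase},\qquad Py'\le3\gamma+2\,\mathbf 1_E\quad\text{in the holding phase}.$$
Integrating these inequalities, we find throughout the holding phase that
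$$f(\eta_t)\le\frac{e^{-4}}4+7\gamma+3\gamma+\frac{2\operatorname{Leb}(E)}P+\gamma\le\frac{e^{-4}}4+15\gamma<\frac1{16}.$$
During this phase, $O_k$ reads register $(k,i)$. By (14) its value is $b$. Hence $W_k\cap I=\emptyset$. ∎

By Lemmas 5, 9 and 10, $W_{k_0}=\emptyset$ with probability at least $7/8-R^{-4}\ge3/4$. In particular $0\notin W_{k_0}$ on this event, which proves (16).

By (F1), for each $b$ a subsequence of $(\mathbb P^{n,b})_n$ converges to a solution $\mathbb P^b$ for $c$ from $\xi$. The function $O_{k_0}(t_*,\cdot)$ is local, and by (F2) almost surely no site flips at time $t_*$ under $\mathbb P^b$. Thus (16) passes to the limit. The event $\{O_{k_0}(t_*,\eta_{t_*})=1\}$ has probability at least $3/4$ under $\mathbb P^{+1}$ and at most $1/4$ under $\mathbb P^{-1}$. The two solutions are distinct. ∎

## 7. Proofs of Corollaries 1 and 2

### 7.1. Proof of Corollary 1

For $s\ge d/2$, apply Theorem 1 with $v_n=Cn^{-d/2}$. For $0<s<d/2$, apply Theorem 2 with $v_n=n^{-s}$.

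For the second assertion, $v_n=Cn^{-d/2}(\log(n+n_0))^a$ is a modulus when $n_0$ is large. Its series (2) diverges exactly when $a\le1/2$. ∎

### 7.2. Proof of Corollary 2

The first and last assertions follow from Theorem 1 and (F3).

Given a boundary condition $\zeta^n$, the dynamics in $B_n$ has rates $c^n_x(\eta)=c_x(\eta_{B_n}\zeta^n_{B_n^c})$ for $x\in B_n$, and zero rates elsewhere. For each $x$, these converge uniformly to $c_x$. By (F1), the corresponding laws are relatively compact and every limit point is a solution. By Theorem 1 there is only one. ∎

## 8. Applications

### 8.1. Long-range majority dynamics

The following model is a spatial analogue of the chains in [BK93]. Let $s>0$ and $\lambda_j=\lambda2^{-js}$ for $j\ge1$, where $\lambda>0$ and $\sum_j\lambda_j<1$. Consider the rates
$$c_x(\eta)=\frac12\Big(1-\eta(x)\sum_{j\ge1}\lambda_j\operatorname{sgn}\sum_{y\in x+B_{2^j}}\eta(y)\Big).$$
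Each site adopts the majority spin of its cube of radius $2^j$ at rate $\lambda_j$, and a fair random spin at rate $1-\sum_j\lambda_j$.

**Proposition 1.** *Condition (1) fails for $s\le d$, but the martingale problem is well posed for every $s\ge d/2$.*

*Proof.* A site $y\in B_{2^j}\setminus B_{2^{j-1}}$ is pivotal for the $j$-th majority around the origin in some configuration. Reversing its spin cannot move another majority in the opposite direction. Hence $\sup_\eta|c_0(\eta^y)-c_0(\eta)|\ge\lambda_j$, and the sum in (1) diverges for $s\le d$.

Assumption $(\mathcal A)$ holds, and $\operatorname{var}_n(c)\le\sum_{2^j>n}\lambda_j=O(n^{-s})$. Corollary 1 applies. ∎

### 8.2. Metropolis dynamics with many-body interactions

Let $(U_A)$ be an interaction indexed by the finite sets $A\subset\mathbb Z^d$, with $\sup_x\sum_{A\ni x}\|U_A\|_\infty<\infty$. The Metropolis rates are
$$c_x(\eta)=\min\Big(1,\ \exp\sum_{A\ni x}\big(U_A(\eta)-U_A(\eta^x)\big)\Big).$$
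The usual route to (1) assumes $\sup_x\sum_{A\ni x}|A|\,\|U_A\|_\infty<\infty$. The next criterion does not involve $|A|$.

**Proposition 2.** *If*
$$\sup_x\sum_{A\ni x,\ A\not\subset x+B_n}\|U_A\|_\infty=O\big(n^{-d/2}\sqrt{\log n}\big),$$
*then the Metropolis rates determine a unique Feller process, and every Gibbs measure of the interaction is invariant for it.*

*Proof.* Assumption $(\mathcal A)$ holds. Since $y\mapsto\min(1,e^y)$ is $1$-Lipschitz, $\operatorname{var}_n(c)$ is at most four times the displayed supremum. Theorem 1 therefore applies. Detailed balance gives $\int\Omega f\,d\mu=0$ for every Gibbs measure $\mu$ and every local $f$, so Corollary 2 gives invariance. ∎

## References

[AGP06] P. Aliferis, D. Gottesman and J. Preskill. Quantum accuracy threshold for concatenated distance-3 codes. *Quantum Inf. Comput.* 6 (2006).

[BH79] J. Bretagnolle and C. Huber. Estimation des densités: risque minimax. *Z. Wahrsch. Verw. Gebiete* 47 (1979).

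[BK93] M. Bramson and S. Kalikow. Nonuniqueness in $g$-functions. *Israel J. Math.* 84 (1993).

[Bré81] P. Brémaud. *Point Processes and Queues: Martingale Dynamics*. Springer, 1981.

[Eza12] F. Ezanno. A coupling construction for spin systems with infinite range interactions. arXiv:1211.1284.

[GG76] L. Gray and D. Griffeath. On the uniqueness of certain interacting particle systems. *Z. Wahrsch. Verw. Gebiete* 35 (1976), 75–86.

[GG77] L. Gray and D. Griffeath. On the uniqueness and nonuniqueness of proximity processes. *Ann. Probab.* 5 (1977), 678–692.

[Gra78] L. Gray. Controlled spin-flip systems. *Ann. Probab.* 6 (1978), 953–974.

[Gra80] L. Gray. Translation invariant spin-flip processes. *Z. Wahrsch. Verw. Gebiete* 51 (1980).

[GT20] C. Gallesco and D. Y. Takahashi. Mixing rates for potentials of non-summable variations. arXiv preprint, 2020.

[HS76] R. Holley and D. Stroock. A martingale approach to infinite systems of interacting processes. *Ann. Probab.* 4 (1976).

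[Jac75] J. Jacod. Multivariate point processes: predictable projection, Radon–Nikodym derivatives, representation of martingales. *Z. Wahrsch. Verw. Gebiete* 31 (1975).

[JÖ03] A. Johansson and A. Öberg. Square summability of variations of $g$-functions and uniqueness of $g$-measures. *Math. Res. Lett.* 10 (2003).

[Kal90] S. Kalikow. Random Markov processes and uniform martingales. *Israel J. Math.* 71 (1990).

[Lac21] D. Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. arXiv:2105.02983.

[Lig72] T. M. Liggett. Existence theorems for infinite particle systems. *Trans. Amer. Math. Soc.* 165 (1972).

[Lig85] T. M. Liggett. *Interacting Particle Systems*. Springer, 1985.

[LS22] Y. H. Ling and J. Scarlett. Simple coding techniques for many-hop relaying. *IEEE Trans. Inform. Theory* 68 (2022). arXiv:2112.07120.

[LYZ24] D. Lacker, L. C. Yeung and F. Zhou. Quantitative propagation of chaos for non-exchangeable diffusions via first-passage percolation. arXiv:2409.08882.

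[RS94] S. Rajagopalan and L. Schulman. A coding theorem for distributed computation. *Proc. 26th ACM Symposium on Theory of Computing*, 1994.
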